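\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\td}{trdeg}
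\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\Av}{Av}

\title[CM relations on subvarieties]{CM relations on subvarieties of fibered powers of elliptic families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cV$ be a complex subvariety, of any dimension $d$, of a fibered power of the Legendre family. We consider the points of $\cV$ that lie in a fiber with complex multiplication and whose coordinates satisfy $d$ independent relations over the endomorphism ring. We prove that at each of them either the discriminant is bounded or the coordinates satisfy a relation over $\Z$ with bounded coefficients. The bounds do not depend on the height of $\cV$. This extends a theorem of Barroero on curves and implies that only finitely many CM fibers contain an optimal subvariety of $\cV$, as predicted by the Zilber-Pink conjecture.
\end{abstract}

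\maketitle

\section{Introduction}

Consider the Legendre curve $E_\lambda$, given by
\[
Y^2Z=X(X-Z)(X-\lambda Z),
\]
as an elliptic scheme over $\mathbb{A}^1\setminus\{0,1\}$, and write $E_\lambda^n\subseteq \mathbb{A}^1\times(\PP^2)^n$ for its $n$-fold fibered power. Its points are the tuples $(\lambda_0,P_1,\dots,P_n)$ with $P_1,\dots,P_n\in E_{\lambda_0}$.

Take a curve in $E^n_\lambda$, defined over $\Qbar$, which dominates the base and on which $P_1,\dots,P_n$ are generically independent. Barroero \cite{Bar} proved that it has only finitely many points at which $E_{\lambda_0}$ has complex multiplication and the coordinates are dependent over $\End(E_{\lambda_0})$. For a subvariety of dimension $d$, the Zilber-Pink conjecture predicts that the points with $d$ independent relations of this kind are not Zariski dense.

The theorem on curves was extended to $\C$ by Barroero and Dill \cite{BD2} and to general abelian schemes by Ferrigno \cite{Fer}. In higher dimension, the case in which all coordinates are torsion is due to Habegger \cite{Hab1}, with a uniform and effective version in \cite{BJST}. Two recent results treat other parts of the conjecture in any dimension. The preprint \cite{OA1} proves it inside one fixed abelian variety. Barroero, Capuano, Ge and Tropeano \cite{BCGT} deal with flat subgroup schemes, which here means relations over $\Z$, under a non-degeneracy hypothesis.

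We prove the prediction on CM fibers for every subvariety, in a uniform form.

\begin{theorem}\label{mainthm}
For all positive integers $n,\Delta$ there is a constant $C=C(n,\Delta)$ with the following property. Let $k\subseteq\C$ be a field of degree at most $\Delta$ over $\Q$, or over a purely transcendental extension of $\Q$. Let $\cV\subseteq E^n_\lambda$ be a closed subset defined by equations of degree at most $\Delta$ with coefficients in $k$. Let $(\lambda_0,P_1,\dots,P_n)\in\cV(\C)$ be such that $E_{\lambda_0}$ has complex multiplication, with discriminant $D_0$, and $P_1,\dots,P_n$ satisfy $\dim\cV$ independent linear relations over $\End(E_{\lambda_0})$. Then either $|D_0|\le C$, or
\[
a_1P_1+\dots+a_nP_n=O
\]
for some $(a_1,\dots,a_n)\in\Z^n\setminus\{0\}$ with $\max|a_\nu|\le C$.
\end{theorem}

For a curve over $\Qbar$ this gives back Theorem 1.1 of \cite{Bar}, now with a bound on the discriminant that does not involve the height of the curve.

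One ingredient of the proof is a recent preprint: the theorem of \cite{OA2} that Dirichlet $L$-functions have no zeros in $\operatorname{Re}s>7/8$. We use it once, in Section \ref{final}, to find a small inert prime. Without it, our argument proves Theorem \ref{mainthm} with the first alternative replaced by: $|D_0|\le p^C$ for every prime $p>C$ with $(D_0/p)=-1$.

The proof in \cite{Bar} counts rational points, and for this it needs the heights of the $P_\nu$ to be polynomial in $|D_0|$. In higher dimension no such bound is available to us, so we proceed differently. We reduce to a counterexample with $n$ minimal and take two steps.

The first step shows that the point has bounded degree over $\Q(\lambda_0)$. It follows the strategy of \cite{OA1}, which builds on Vojta's method in the form of Faltings \cite{Fal} and on the comparison of measures of Ullmo \cite{Ull} and Zhang \cite{Zha}. The separation of the coordinates by the size of their heights, the copying of coordinates of lower height, the application of Ax's theorem to products and the use of the product theorem to bound fields of definition are all found in \cite{OA1}. Our elliptic curves vary, and this produces errors proportional to the height of the $j$-invariant. We obtain a gain of that size from the conjugates of $E_{\lambda_0}$ near the cusp, where the measures become tropical, as in Gubler's work \cite{Gub}.

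The second step is local. At a prime $p$ inert in the endomorphism ring, the $\gg|D_0|^{1/3}$ conjugates of our point lie in an extension of $\Q_p$ of bounded degree. Their $p$-adic elliptic logarithms all satisfy the same linear equations. By the Ax-Schanuel theorem they are isolated solutions, and we show that there are at most $p^{O(1)}$ of these. For earlier $p$-adic approaches to related problems see \cite{BP} and \cite{DP}.

Here are two examples. The points with distinct rational abscissas $u_1,\dots,u_n\neq0,1$ are generically independent, as one sees from the ramification at $\lambda=u_\nu$. A bounded relation among them therefore forces $\lambda_0$ to have bounded degree. So they are independent over $\End(E_{\lambda_0})$ as soon as $|D_0|$ exceeds a constant depending only on $n$. Next, consider the surface of the tuples $(\lambda,P_1,P_2,Q_1,Q_2)$ with abscissas $2,3,u,1-u$. Take its points in CM fibers at which $Q_1$ and $Q_2$ both have a non-zero multiple in $\End(E_{\lambda_0})P_1+\End(E_{\lambda_0})P_2$. By Theorem \ref{mainthm} they lie on finitely many curves.

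We now state the consequence for the Zilber-Pink conjecture. Let $\cE\to S$ be a non-isotrivial elliptic scheme over a smooth irreducible complex curve, with $n$-fold fibered power $\cA$. The special subvarieties of $\cA$ are the components of flat subgroup schemes and the components of algebraic subgroups of CM fibers. The defect $\delta(W)$ of an irreducible subvariety $W$ is its least codimension in a special subvariety. One calls $W\subseteq\cV$ optimal if $\delta(W')>\delta(W)$ for all irreducible $W'$ with $W\subsetneq W'\subseteq\cV$. The conjecture says that $\cV$ has finitely many optimal subvarieties.

\begin{theorem}\label{ZP}
Let $\cV$ be an irreducible subvariety of $\cA$. Then only finitely many CM fibers contain an optimal subvariety of $\cV$.
\end{theorem}

Each of these fibers contains finitely many optimal subvarieties, by \cite{OA1} and \cite{BD1}. This settles the CM part of the conjecture for $\cA$. The part concerning flat subgroup schemes is not proved here, and we do not make $C$ effective. A proof of the conjecture for all mixed Shimura varieties has been announced, as reported in \cite{Semi}, but to our knowledge it has not appeared.

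\section{Proof of Theorem \ref{ZP}}

The rank of a point in a CM fiber of $\cA$ is $n$ minus the maximal number of independent relations among its coordinates over the endomorphism ring.

\begin{lemma}\label{lemdense}
Let $\cV\subseteq\cA$ be irreducible and dominate $S$, and suppose that its coordinates are generically independent over $\Z$. Then its points in CM fibers of rank at most $n-\dim\cV$ are not Zariski dense.
\end{lemma}

\begin{proof}
For the Legendre family, Theorem \ref{mainthm} puts these points in finitely many fibers and finitely many proper flat subgroup schemes. In general, $\cE$ becomes a pull-back of the Legendre family by a non-constant map on a finite cover of a dense open subset of $S$. Take a component of the preimage of $\cV$ that dominates $\cV$. The closure of its image in $E^n_\lambda$ has the same dimension and satisfies the same hypotheses, and it would inherit a dense set of such points.
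\end{proof}

To pass to optimal subvarieties we cut them down to points; compare \cite{BD1}. Suppose that $\cV$ has infinitely many optimal subvarieties $W$ lying in distinct CM fibers. They stay optimal in any smaller subvariety that contains them. So we may assume that they are Zariski dense in $\cV$ and that $\cV$ dominates $S$. Choose a maximal set of coordinates that are generically independent on $\cV$, say $n'$ of them. Then
\[
\delta(W)<\delta(\cV)\le n'+1-\dim\cV .
\]
For each $W$, choose $\dim W$ coordinates onto which $W$ projects surjectively. The points of $W$ at which these are torsion are dense in $W$ and have rank at most $\delta(W)\le n'-\dim\cV$. Projecting $\cV$ to the $n'$ independent coordinates, we contradict Lemma \ref{lemdense}. This proves Theorem \ref{ZP}.

\section{Preliminaries}

\subsection{Sequences}
We shall work with sequences of counterexamples, indexed by $i$, and we fix a non-principal ultrafilter on the indices. The index is usually omitted. A statement about sequences is meant for almost all $i$, that is, on a set of the ultrafilter, and limits are taken along the ultrafilter. The words ``bounded'' and ``fixed'' and the symbols $\ll$, $\asymp$, $O$, $o$ refer to the dependence on $i$. For positive sequences $a,b$ we always have $a\ll b$ or $b=o(a)$.

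Let $\bK$ be the field of sequences in $\Qbar\subseteq\C$, modulo equality for almost all $i$. It is isomorphic to $\C$ over $\Qbar$. An irreducible projective variety over $\bK$ is a sequence of irreducible varieties of bounded degree. A constructible condition over $\Qbar$ holds at a $\bK$-point if and only if it holds at almost all of its terms. The \emph{locus} of a point over an algebraically closed subfield of $\bK$ is the smallest subvariety over that subfield containing the point.

\subsection{Complex multiplication}
From now on $\lambda=(\lambda_i)$ is a sequence such that $E=E_\lambda$ has complex multiplication by an order $\cO$ of discriminant $D$, with $|D|\to\infty$. We embed $\cO$ in $K=\Q(\sqrt D)$ by its action on differentials. We need the following facts on the invariant $j_E$.

First, $j_E$ is an algebraic integer, and a prime $p$ with $(D/p)=-1$ splits completely in $K(j_E)/K$ \cite[Chapters 5 and 10]{Lang}. By Siegel's theorem and \cite[Lemma 3]{Hab2},
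\begin{equation}\label{siegel}
[K(j_E):K]\gg|D|^{1/3},\qquad \Lambda:=h(j_E)\to\infty .
\end{equation}
Also $h(\lambda)\ll\Lambda$. Next, if $E$ has a point of order $N$ over a field $k\supseteq K(\lambda)$, then Euler's function at $N$ is at most $6[k:K(j_E)]$ \cite[Theorem 6.2]{BC}. Thus torsion points of bounded degree over $\Q(\lambda)$ have bounded order.

Let $\bF\subseteq\bk$ be the subfields of $\bK$ of the sequences of bounded degree over $\Q$ and over $\Q(\lambda_i)$ respectively. Both are algebraically closed, and $\lambda\notin\bF$ by \eqref{siegel}. Hence $E$, \emph{as a curve over $\bK$}, has endomorphism ring $\Z$. A \emph{character} of $E^g$ is a homomorphism $E^g\to E$ given by a fixed $\chi\in\Z^g$.

The letter $k$ will denote a sequence of number fields containing $K(\lambda,E[15])$, so that $E$ has everywhere good reduction over $k$. We call $k$ \emph{admissible} if $[k:\Q(\lambda)]$ is bounded. We let $\sigma$ run over the $K$-embeddings $k\to\C$ and write $\Av_\sigma$ for the average over them. Implied constants never depend on $\sigma$. Identify $E^\sigma(\C)$ with $\C/(\Z+\tau_\sigma\Z)$, where $\tau_\sigma$ is in the usual fundamental domain, and put $t_\sigma=\operatorname{Im}\tau_\sigma$. As $j_E$ is integral, its $q$-expansion gives
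\begin{equation}\label{cusp}
2\pi\Av_\sigma t_\sigma=\Lambda+O(1).
\end{equation}

\subsection{Heights}
Heights, arithmetic intersection numbers and sums over places are normalized so as not to depend on the field. The N\'eron-Tate height $\hh$ is the square of a Hermitian norm $\|\cdot\|$ on $E(\Qbar)\otimes\R$, which is a vector space over $\cO\otimes\R=\C$. For $y\in E^g(\Qbar)$, let $M_y\subseteq\C^g$ be the common kernel of the linear forms $\ell$ with $\ell(y)=0$ in this space. It is defined over $K$ and its dimension is the rank $\rk y$.

Let $\ov L$ be the line bundle of the zero section on the N\'eron model of $E$, metrized by the N\'eron functions. It is nef, its height is $\hh$, and its curvature is $\sqrt{-1}\,dz\wedge d\bar z/2t_\sigma$. A linear form $\ell\in K^g$ defines a Hermitian $\Q$-line bundle $\ell^*\ov L$ on the model of $E^g$. We call a rational combination $\sum c_\nu\ell_\nu^*\ov L$ \emph{cubical}. By the theorem of the cube it depends only on the Hermitian form $\sum c_\nu|\ell_\nu|^2$. It is nef when this form is semipositive. Intersection numbers on a subvariety are computed on its closure in the model, and those of nef bundles are non-negative. For smooth functions $\varphi=(\varphi_\sigma)$, we obtain $\ov B(\varphi)$ from $\ov B$ by multiplying the metrics by $e^{-\varphi_\sigma}$. This adds to the height of a point the average of $\varphi$ over its conjugates.

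Let $\xi=X/Z$ be the abscissa. The explicit formulas for N\'eron functions \cite[Chapter VI]{Sil} give numbers $c_v\ge0$, zero for all but finitely many places $v$, such that:
\begin{itemize}
\item[(H1)] $\sum_vc_v\ll\Lambda$, and the logarithms of the $v$-adic metrics of $2\ov L$ and of the standard bundle $\xi^*\ov{\cO_{\PP^1}(1)}$ differ by at most $c_v$;
\item[(H2)] a point with $\log|\xi|_v>c_v$ reduces to $O$ if $v$ is finite, and is represented by some $z$ with $|z|<1/4$ if $v$ is infinite.
\end{itemize}
Indeed one can take $c_\sigma\ll t_\sigma$, while $c_v$ is bounded above $2$ and zero at the other finite places.

For $\cX\subseteq E^g$ of dimension $d$, let $\hh(\cX)$ be the $(d+1)$-fold self-intersection on $\cX$ of the sum of the pull-backs of $\ov L$ by the coordinates. If $\cX$ has equations of bounded degree and height at most $T$, then $\hh(\cX)\ll T+\Lambda$, by (H1) and the arithmetic B\'ezout theorem.

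A section is \emph{small} if it is non-zero, integral and has all supremum norms at most $1$.

\begin{proposition}[{\cite[Theorem 2.2]{Yuan}}]\label{yuan}
Let $\ov P,\ov Q$ be nef Hermitian $\Q$-line bundles on a projective arithmetic variety of dimension $d+1$. If $\ov P^{d+1}>(d+1)\ov P^d\ov Q$, then a positive multiple of $\ov P-\ov Q$ has a small section.
\end{proposition}

Yuan assumes ampleness; one reduces to this by adding the same small ample bundle to $\ov P$ and $\ov Q$.

Let $R\ne0$ be a form over $k$ of multidegree $(\delta_1,\dots,\delta_s)$ on $\PP^{d_1}\times\dots\times\PP^{d_s}$. Its index at a point is the least value of $\sum|\alpha_j|/\delta_j$ over the exponents $(\alpha_1,\dots,\alpha_s)$ occurring in its Taylor expansion there.

\begin{proposition}[{\cite[\S1, Corollary]{Eve}}]\label{product}
For $\theta>0$ there is $C=C(\theta,d_1,\dots,d_s)$ with the following property. Suppose that $\delta_j\ge C\delta_{j+1}$ for $j<s$, that $\delta_s\ge C$, and that $R$ has index at least $\theta$ at $(\xi_1,\dots,\xi_s)$. Then some $\xi_j$ lies on a proper subvariety of $\PP^{d_j}$ of degree at most $C$ and height at most $C(h(R)+\delta_1)/\delta_j$, defined over an extension of $k$ of degree at most $C$.
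\end{proposition}

The case $s=1$ follows from the case $s=2$ by adding a factor $\PP^1$.

\subsection{Uniformisation}
We use two forms of the Ax-Schanuel theorem.

\begin{proposition}\label{AS}
\emph{(i) \cite{Ax}} Let $A$ be a complex abelian variety, $M\subseteq\Lie A$ a subspace and $Z\subseteq y+\exp M$ an irreducible analytic germ at $y$. If $y+B$ is the smallest coset containing $Z$, then
\[
\dim Z^{\rm Zar}+\dim(M\cap\Lie B)\ge\dim B+\dim Z .
\]
\emph{(ii) \cite[Theorem 1.1]{Gao}} Let $Z$ be an irreducible germ of an analytic curve in the $n$-fold fibered power of the Legendre family, contained neither in a fiber nor in a proper flat subgroup scheme. If $\tau,z_1,\dots,z_n$ are the uniformising coordinates on $Z$, then
\[
\dim Z^{\rm Zar}+\td_\C\C(\tau,z_1,\dots,z_n)\ge n+2 .
\]
\end{proposition}

For $\Omega\in\bigwedge^d(\C^g)^*$, let $|\Omega|^2$ be the associated semipositive invariant $(d,d)$-form on the $g$-th power of a complex elliptic curve. It is normalized so that $|\ell_1\wedge\dots\wedge\ell_d|^2$ is the product of the forms $\ell_\nu^*(\sqrt{-1}\,dz\wedge d\bar z/2\operatorname{Im}\tau)$.

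\begin{lemma}\label{lemq}
Let $\cX\subseteq E^g$ be irreducible of dimension $d$ over $\bK$. There is a fixed Hermitian form $q_\cX$ such that $q_\cX(\Omega)$ is the integral of $|\Omega|^2$ over $\cX_i^\sigma$, for almost all $i$ and all $\sigma$, and also over $\cX^\iota$, for every $\Qbar$-isomorphism $\iota:\bK\to\C$.
\end{lemma}

\begin{proof}
Spread $\cX$ out to a flat family over an irreducible $\Qbar$-variety, which dominates the $\lambda$-line. Almost all $\cX_i$ and all $\cX^\iota$ are fibers of it. In real coordinates the homology class of a fiber is locally constant. It is invariant under $\mathrm{SL}_2(\R)$, the Hodge group of a curve without complex multiplication. The forms $|\Omega|^2$ for different $\tau$ are translates of each other under this group, so their integral is constant in the family.

If $\Omega=\ell_1\wedge\dots\wedge\ell_d$ with $\ell_\nu\in K^g$, the integral over $\cX_i^\sigma$ is an algebraic intersection number and does not depend on $\sigma$. By continuity and polarization in each $\ell_\nu$, these values determine the Hermitian form.
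\end{proof}

We call a fixed subspace $M\subseteq\C^g$ \emph{transverse} to $\cX$ if it meets the tangent space at a general point of $\cX^\iota$ only in $0$. Equivalently, $q_\cX(\ell_1\wedge\dots\wedge\ell_d)>0$ for some linear forms $\ell_\nu$ vanishing on $M$. So the notion does not depend on $\iota$.

\begin{lemma}\label{lemtan}
Let $\cY=\prod\cY_j$, with $\cY_j\subseteq E^{g_j}$ irreducible over $\bK$, and suppose that $M\subseteq\bigoplus\C^{g_j}$ is not transverse to $\cY$. Then for some $j$ there is a non-zero $\bv\in\Q^{g_j}$ lying in $M+T$, for the tangent space $T$ at a general point of $\cY^\iota$.
\end{lemma}

\begin{proof}
Let $U$ be the open set of smooth points $y$ where $e=\dim(M\cap T_y)\ge1$ is minimal. Let $\theta$ act by a non-zero scalar on each $\C^{g_j}$. It preserves $T_y$. By the constant rank theorem, the germ $Z$ of $\cY^\iota\cap(y+\exp\theta M)$ at $y\in U$ is smooth of dimension $e$. Take $B\ne0$ as in Proposition \ref{AS}(i). The subspaces $T_yZ^{\rm Zar}$ and $\theta M\cap\Lie B$ of $\Lie B$ meet in dimension at most $e$, so they span $\Lie B$. Hence $\theta^{-1}\Lie B\subseteq M+T_y$.

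This is a closed analytic condition on $(\theta,y)$, and there are countably many $B$. Thus one $B$ satisfies it for all $\theta$ and all $y\in U$. Varying $\theta$, we see that the projections of $\Lie B$ to the $\C^{g_j}$ lie in $M+T_y$. They are defined over $\Q$, because $E^\iota$ has no complex multiplication.
\end{proof}

\section{Small sections and equidistribution}\label{secsmall}

In this section $E^g=A_0\times\dots\times A_m$, with $A_j=E^{g_j}$ and $g_j\ge0$. We are given positive sequences $H_j$ and a point $y=(y_0,\dots,y_m)\in E^g(\bK)$ with
\begin{equation}\label{scales}
H_0=\Lambda,\qquad H_{j-1}=o(H_j),\qquad \hh(y_j)\ll H_j .
\end{equation}
Put $H=H_m$ and $a_j=\lceil\sqrt{H/H_j}\,\rceil$. Then $a_j^2H_j\asymp H$, $a_j=o(a_{j-1})$ and $a_0^2=o(H)$. Let $a$ be the map that multiplies the $j$-th factor by $a_j$. We say that a fixed subspace $M\subseteq\C^g$ \emph{carries} $y$ if $\|\ell(ay)\|^2=o(H)$ for every fixed linear form $\ell$ vanishing on $M$.

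For $j\ge1$, the elements of height $o(H_j)$ form an algebraically closed subfield $\bK_j$ of $\bK$ containing $\lambda$. We consider two cases:
\begin{itemize}
\item[(a)] $g_0=0$, and $\cX_j$ is the locus of $y_j$ over $\bK_j$ for $j\ge1$;
\item[(b)] $\cX_j$ is the locus of $y_j$ over $\bk$ for all $j$.
\end{itemize}
Choose a field of definition $k$ for the $\cX_j$, admissible in case (b). In case (a), $\cX_j$ has equations of height $o(H_j)$. In case (b) it has equations of height $\ll H_j$. Indeed, the forms of a given degree vanishing on $\cX_j$ are those vanishing at the conjugates of $y_j$ over $k$, and boundedly many conjugates impose all these linear conditions.

Put $\cX=\prod\cX_j$, $d_j=\dim\cX_j$, $d=\sum d_j$ and $w=\prod a_j^{2d_j}$. Let $\ov L_j$ be the sum of the pull-backs of $\ov L$ by the coordinates of $A_j$, and let $\ov G=\sum a_j^2\ov L_j$. Expanding the intersection numbers on the product $\cX$ we get
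\begin{equation}\label{G}
G^d\ll w,\qquad \ov G^{d+1}\ll w\kappa,\qquad\text{where }\kappa=\sum_{g_j>0}a_j^2\big(\hh(\cX_j)+\Lambda\big).
\end{equation}
We have $\kappa\ll H$ in both cases, and $\kappa=o(H)$ in case (a).

\begin{lemma}\label{lemvojta}
Let $\ov B$ be a cubical bundle whose Hermitian form lies between two fixed multiples of that of $\ov G$. Let $\varphi_\sigma$ be smooth functions on $A_0^\sigma(\C)$ with gradient $\ll a_0^2$ in the coordinates $z$. In case (a), suppose that they all equal one constant, which is $o(H)$. If a positive multiple of $\ov B(\varphi)$ has a small section on $\cX$, then $h_{\ov B(\varphi)}(y)\ge-o(H)$.
\end{lemma}

\begin{proof}
Let $s$ be a small section of $r\ov B(\varphi)$. We may take $r$ as large as we like. For each $j$ choose $d_j$ coordinates of $A_j$ whose abscissas $\xi_j=(\xi_{j\nu})_\nu$ are algebraically independent on $\cX_j$. Let $\ov L_{j\nu}$ be the corresponding pull-backs of $\ov L$. As each $y_j$ is generic, the morphism $\xi:\cX\to(\PP^1)^d$ is \'etale at $y$ and takes finite values there. Expand $s$ at $y$ in the variables $\xi_j-\xi_j(y_j)$. Choose an exponent $\alpha=(\alpha_j)$ that occurs and minimizes
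\[
\theta=\sum_j|\alpha_j|/(ra_j^2).
\]

We first show that $\theta=o(1)$. Let $Z$ be the divisor of $s$ on the generic fiber, and let $R$ be a polynomial over $k$ with divisor $\xi_*Z$. Then $s$ divides $R\circ\xi$ near $y$. The degree of $R$ in $\xi_{j\nu}$ is the intersection number of $rB$ with the $d-1$ bundles $2L_{j'\nu'}$ for $(j',\nu')\ne(j,\nu)$. We bound $B$ by a multiple of $G$, of which only the summand $a_j^2L_j$ contributes. So this degree is $\ll ra_j^2$. We can therefore homogenize $R$ on $\prod_{d_j>0}\PP^{d_j}$ with degrees $\delta_j\asymp ra_j^2$, and its index at $\xi(y)$ is $\gg\theta$.

In case (a) we also bound $h(R)$. Up to $O(\sum\delta_j)$, it is the height of $Z$ with respect to the $d$ bundles $\xi_{j\nu}^*\ov{\cO_{\PP^1}(1)}$. By (H1), replacing these one at a time by the $2\ov L_{j\nu}$ changes it by $O(\Lambda\sum\delta_j)=O(r\kappa)$. Since $s$ is small and the $\ov L_{j\nu}$ are nef,
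\[
\prod\ov L_{j\nu}\cdot Z\le r\,\ov B(\varphi)\cdot\prod\ov L_{j\nu}\cdot\cX\ll r(\kappa+|\varphi|).
\]
Thus $h(R)=o(rH)$.

If $\theta\gg1$, Proposition \ref{product} puts some $\xi_j(y_j)$ on a proper subvariety of $\PP^{d_j}$ of bounded degree. In case (a) this subvariety has height $o(H_j)$, so it is defined over $\bK_j$. In case (b) it is defined over $\bk$. Both contradict the choice of $\cX_j$. Hence $\theta=o(1)$.

Now let $\psi_j$ be the formal inverse of $\xi_j-\xi_j(y_j)$ at $y_j$. The reciprocals of the abscissas of $\psi_j-y_j$ are power series without constant term. They arise by the implicit function theorem from equations of bounded degree and height $\ll H_j$, with non-zero Jacobian. The usual majorant estimate gives radii $\rho_{j,v}\le1$, for the places $v$ of $k(y)$, with
\[
\sum_v\log\rho_{j,v}^{-1}\ll H_j+\sum_vc_v\ll H_j ,
\]
such that on the open polydisc of radius $\rho_{j,v}$ these series converge and are smaller than $e^{-c_v}$.

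We apply (H2) on the product of these polydiscs. For finite $v$ it maps into the residue class of $y$, where $r\ov B$ has a generator $e$ of constant norm. For infinite $v$ it maps into the set of $y+z$ with all $|z_\nu|<1/4$. There $r\ov B$ has a holomorphic generator $e$ whose logarithmic norm is a Hermitian form in $z$ with coefficients $O(ra_0^2)$. So $\log\|e\|$ varies by $O(ra_0^2)$, also in the metric of $r\ov B(\varphi)$.

Write $s=fe$ and let $f_\alpha$ be the Taylor coefficient of exponent $\alpha$. By minimality of $\alpha$, the vector $f_\alpha e(y)$ does not depend on the generator. It is non-zero and rational over $k(y)$. Cauchy's inequality at each place gives
\[
-r\,h_{\ov B(\varphi)}(y)=\sum_v\log\|f_\alpha e(y)\|_v\le O\Big(\sum_j|\alpha_j|H_j+ra_0^2\Big)=O(r\theta H+ra_0^2)=o(rH).\qedhere
\]
\end{proof}

Suppose that $M$ carries $y$, and that $\Omega=\ell_1\wedge\dots\wedge\ell_d$ has $q_\cX(\Omega)>0$, with all $\ell_\nu$ vanishing on $M$. Choose $\ell'_\nu\in K^g$ tending to $\ell_\nu$ and put $\ov N=\sum(\ell'_\nu\circ a)^*\ov L$. This bundle is nef and its form is bounded by a fixed multiple of that of $\ov G$. Since $\cX$ is a product, we have $c_1(\ov N)^d=d!\,w\,|\ell'_1\wedge\dots\wedge\ell'_d|^2$ on it. Therefore
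\begin{equation}\label{N}
N^d\asymp w,\qquad h_{\ov N}(y)=o(H).
\end{equation}

\begin{proposition}\label{high}
In case (a), if $M$ carries $y$ and is transverse to $\cX$, then $\hh(y_j)=o(H_j)$ for all $j$.
\end{proposition}

\begin{proof}
We may assume $g>0$. Take $\ov P=\ov N(\kappa)$ and $\ov Q=\varepsilon\ov G$. By \eqref{G} and \eqref{N}, we have $\ov P^{d+1}\gg w\kappa$ and $\ov P^d\ov Q\ll\varepsilon w\kappa$. So Proposition \ref{yuan} applies for a small fixed rational $\varepsilon>0$. Lemma \ref{lemvojta} gives
$\varepsilon\sum a_j^2\hh(y_j)\le h_{\ov N}(y)+\kappa+o(H)=o(H)$.
\end{proof}

\begin{proposition}\label{low}
In case (b), suppose that $M$ carries $y$ and that $d_0\ge1$. Then there is a non-zero $\bv\in\Q^{g_0}$ such that $M+\C\bv$ is not transverse to $\cX$.
\end{proposition}

\begin{proof}
Suppose not. For each $\bv$ choose $\Omega_\bv=\ell_1\wedge\dots\wedge\ell_d$ with $q_\cX(\Omega_\bv)=1$ and all $\ell_\nu$ vanishing on $M+\C\bv$. Put $\mathbb T=(\R/\Z)^{g_0}$ and define
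\[
b:A_0^\sigma(\C)\to\mathbb T,\qquad b(z)=\operatorname{Im}(z)/t_\sigma .
\]
Let $\mu_{\bv,\sigma}$ be the image on $\mathbb T$ of the probability measure $|\Omega_\bv|^2$ on $\cX^\sigma$. Let $\mu_\sigma$ be the image of the uniform probability measure on the conjugates of $y_0$ above $\sigma$.

\emph{Step 1: the measures are close.} We claim that, for fixed $\bv$ and a fixed smooth function $f$ on $\mathbb T$,
\begin{equation}\label{equi}
\Av_\sigma t_\sigma|\mu_{\bv,\sigma}(f)-\mu_\sigma(f)|=o(\Lambda).
\end{equation}
Let $e_\sigma$ be the sign of $\mu_{\bv,\sigma}(f)-\mu_\sigma(f)$ and put $\varphi_\sigma=t_\sigma(1+e_\sigma f\circ b)$. The first derivatives of $\varphi_\sigma$ are bounded and the second are $O(1/t_\sigma)$. After scaling $f$ by a small fixed constant, $0\le\varphi_\sigma\le2t_\sigma$ and $\ov L_0(\varphi)$ is nef. Let $I_\bv$ and $I$ be the averages over $\sigma$ of the integrals of $t_\sigma(1+e_\sigma f)$ against $\mu_{\bv,\sigma}$ and $\mu_\sigma$. The left side of \eqref{equi} is $I_\bv-I$.

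Construct $\ov N$ from $\Omega_\bv$. For fixed $C\ge1$ and rational $0<\varepsilon\le1/C$, consider the nef bundles
\[
\ov U=(a_0^2\ov L_0)(a_0^2\varphi+C\varepsilon H),\qquad \ov U'=(a_0^2\ov L_0)(a_0^2I_\bv).
\]
By \eqref{cusp} and \eqref{G}, every product of $d+1$ factors among $\ov N,\ov U,\ov U'$ is non-negative and $O(wH)$, independently of $C$ and $\varepsilon$. Moreover $\ov N^d(\ov U-\ov U')=(C\varepsilon H+o(H))N^d$. For $\ov P=\ov N+\varepsilon\ov U$ and $\ov Q=\varepsilon\ov U'$ we obtain
\[
\ov P^{d+1}-(d+1)\ov P^d\ov Q\ge(d+1)\big(C\varepsilon^2H+o(H)\big)N^d-O(\varepsilon^2wH).
\]
By \eqref{N} we can fix $C$ so that this is positive for all $\varepsilon$. Proposition \ref{yuan} and Lemma \ref{lemvojta} then give $\varepsilon a_0^2(I-I_\bv)+C\varepsilon^2H\ge-o(H)$. Thus $I_\bv-I\ll\varepsilon\Lambda$ for every small $\varepsilon$, which is \eqref{equi}.

Enumerate as $(\bv_u,f_u)_{u\ge1}$ the pairs $(\bv,f)$, with $f$ in a countable dense set of smooth functions bounded by $1$. Put
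\[
\eta_\sigma=t_\sigma^{-1}+\sum_u2^{-u}|\mu_{\bv_u,\sigma}(f_u)-\mu_\sigma(f_u)| .
\]
By \eqref{siegel} and \eqref{equi}, $\Av_\sigma t_\sigma\eta_\sigma=o(\Lambda)$. By \eqref{cusp} we can choose $\sigma=(\sigma_i)$ with $\eta_\sigma\to0$. For this choice $t_\sigma\to\infty$, and all the $\mu_{\bv,\sigma}$ have the same weak limit $\mu$, a probability measure.

\emph{Step 2: the support of $\mu$.} We use the valuation argument of Bieri and Groves \cite{BG}. The function $\operatorname{val}=-\log|\cdot|/2\pi t_\sigma$, taken modulo null sequences, is a valuation on the field of complex sequences. Put $q=e^{2\pi\sqrt{-1}\tau_\sigma}$ and $u=e^{2\pi\sqrt{-1}z}$. The function
\[
\xi'(z)=\sum_{l\in\Z}\frac{q^lu}{(1-q^lu)^2}
\]
is an affine function of the abscissa. If $\operatorname{Im}(z)/t_\sigma$ tends to $\beta\in(0,1)\setminus\{1/2\}$, then $\operatorname{val}\xi'(z)=\min(\beta,1-\beta)$. Take a countable field of complex sequences that contains $q$ and over which $E^\sigma$, $\xi'$ and $\cX_0^\sigma$ are defined. Let $\Gamma\supseteq\Q$ be the countable group of real numbers in the divisible hull of its value group.

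A point $(\beta_\nu)$ in the support of $\mu$ is the limit of $b(P)$ for a sequence of points $P\in\cX_0^\sigma(\C)$. The coordinates of $P$ have transcendence degree at most $d_0$ over our countable field. Elements whose values are $\Q$-independent modulo the value group are algebraically independent. So the $\beta_\nu$ span a $\Q$-subspace of $\R/\Gamma$ of dimension at most $d_0$. It follows that the support of $\mu$ is covered by countably many cosets of $d_0$-dimensional subtori of $\mathbb T$. One of them, $\Pi$, has $\mu(\Pi)>0$.

\emph{Step 3: the choice of $\bv$.} Take a basis $\chi_1,\dots,\chi_{g_0}$ of the characters of $A_0$ such that $\chi_\nu$ is constant on $\Pi$ for $\nu>d_0$. Let $\bv$ be the first vector of the dual basis. As the factors of $\Omega_\bv$ vanish on $\bv$, its restriction to $\cX$ is a sum of forms $\chi_J\wedge\Omega_J$. Here $J\subseteq\{2,\dots,g_0\}$ has $d_0$ elements, $\chi_J=\bigwedge_{\nu\in J}\chi_\nu$, and $\Omega_J$ comes from $\cX_1\times\dots\times\cX_m$. Hence $\mu_{\bv,\sigma}$ is at most a fixed multiple of the sum of the measures $b_*(|\chi_J|^2|_{\cX_0^\sigma})$.

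The map $(\chi_\nu)_{\nu\in J}$ sends the measure of index $J$ to a fixed multiple of the Haar measure on $(\R/\Z)^{d_0}$. The same then holds for its limit. This map sends $\Pi$ to a null set, since $J$ contains an index larger than $d_0$. Therefore $\mu(\Pi)=0$, a contradiction.
\end{proof}

\section{Fields of definition}

\begin{proposition}\label{rank}
Let $y\in E^g(\bK)$ be such that $\chi(y)\notin E(\bk)$ for every non-zero character $\chi$. Then
\[
\td_{\Q(\lambda)}\Q(\lambda,y)+\rk y\ge g ,
\]
where the transcendence degree is computed in $\bK$.
\end{proposition}

\begin{proof}
The groups $\{\chi:\hh(\chi(y))\ll T\}$, for sequences $T\ge\Lambda$, form a finite chain of saturated subgroups of $\Z^g$. After a change of coordinates in $\mathrm{GL}_g(\Z)$ we are thus in the situation \eqref{scales}, with the further property
\begin{equation}\label{exact}
\hh(\chi(y_j))\asymp H_j\quad\text{for all $j\ge1$ and all non-zero characters $\chi$ of $A_j$.}
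\end{equation}
Let $M$ be the limit of $aM_y$ in the Grassmannian, so that $\dim M=\rk y$. A form $\ell$ vanishing on $M$ is a limit of forms $\ell'$ with $\ell'(ay)=0$. Since $\hh(ay)\ll H$, it follows that $M$ carries $y$.

Let $\cY_0$ be the locus of $y_0$ over $\bk$, let $\cY_j$ be the locus of $y_j$ over $\bK_j$ for $j\ge1$, and put $\cY=\prod\cY_j$. The points $y_0,\dots,y_{j-1}$ are defined over $\bK_j$, so $\dim\cY\le\td_{\Q(\lambda)}\Q(\lambda,y)$. It is then enough to show that $M+T=\C^g$, where $T$ is the tangent space at a general point of $\cY^\iota$. We prove this for every $M$ that carries $y$, by induction on $g$ with the $H_j$ fixed. The case $g=0$ is trivial.

Suppose that some non-zero $\bv\in\Q^{g_j}$ lies in $M+T$ for general $T$. Apply to the $j$-th factor a surjective homomorphism $A_j\to E^{g_j-1}$ whose differential kills $\bv$. This preserves all the hypotheses, and maps loci onto loci and general tangent spaces onto general tangent spaces. So we conclude by induction.

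If there is no such vector, we derive a contradiction. By Lemma \ref{lemtan}, $M$ is transverse to $\cY$, and then so is $M+\C\bv$ for every non-zero $\bv\in\Q^{g_0}$. If $g_0=0$, Proposition \ref{high} contradicts \eqref{exact}. So let $g_0>0$. Then $\dim\cY_0\ge1$ by the hypothesis on $y$.

For $j\ge1$, the variety $\cY_j$ is defined over an algebraically closed field $F_j\subseteq\bK_j$ of finite transcendence degree containing $\lambda$. Choose $u_j\in E^{e_j}(F_j)$ whose abscissas form a transcendence basis of $\bk F_j$ over $\bk$. Let $\cY'_j\subseteq\cY_j$ be the locus of $y_j$ over the algebraic closure of $\bk F_j$, and put $\cY'_0=\cY_0$.

Every subspace $M'$ transverse to $\cY$ is transverse to $\prod\cY'_j$. Indeed, the conjugates of $y_j$ under $\operatorname{Aut}(\bK/F_j)$ are Zariski dense in $\cY_j$. So some product of conjugates of the $\cY'_j$ meets the open set of smooth points of $\cY$ where $M'\cap T=0$, and $M'$ is transverse to that product. By Lemma \ref{lemq} and Fubini's theorem, that product has the same form $q$ as $\prod\cY'_j$.

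Now let $\cX_0=\cY_0$, and for $j\ge1$ let $\cX_j\subseteq A_j\times E^{e_j}$ be the locus of $(y_j,u_j)$ over $\bk$. The projection $\cX_j\to E^{e_j}$ is smooth at $(y_j,u_j)$, and $\cY'_j$ is the component of the fiber through that point. Hence $(M+\C\bv)\times0$ is transverse to $\prod\cX_j$ for every non-zero $\bv\in\Q^{g_0}$. Since $\hh(u_j)=o(H_j)$, the subspace $M\times0$ carries the enlarged point. This contradicts Proposition \ref{low}.
\end{proof}

We shall apply this to differences of conjugates. The next lemma provides the hypothesis.

\begin{lemma}\label{lemgal}
Let $P,Q\in E(\bK)$ with $P\notin E(\bk)$, let $k$ be admissible and fix $\delta\ge1$. Then the Haar measure of the set $\Sigma$ of $\gamma\in\operatorname{Gal}(\Qbar/k)$ with $[k(\gamma P-Q):k]\le\delta$ tends to $0$.
\end{lemma}

\begin{proof}
Suppose that the measure is $\gg1$. For $\gamma\in\Sigma^{-1}\Sigma$, the point $\gamma P-P$ has degree at most $\delta^2$. A symmetric set of measure $\gg1$ containing the identity generates a subgroup of bounded index in boundedly many steps. Also $\gamma\gamma'P-P=\gamma(\gamma'P-P)+(\gamma P-P)$. So, after a bounded extension of $k$, there is a fixed $\delta'$ such that each $\gamma P-P$ is fixed by a normal subgroup of index at most $\delta'$.

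Decompose the image of $P$ in $E(\Qbar)\otimes\R$ into non-zero isotypic components $P_\pi$. For a given $\gamma$, all the irreducible representations $\pi$ with $\gamma P_\pi\ne P_\pi$ factor through one group of order at most $\delta'$. So there are at most $\delta'$ of them. Each non-trivial $\pi$ has this property for at least half of all $\gamma$. Hence at most $2\delta'$ non-trivial $\pi$ occur, each with kernel of index at most $\delta'$.

After another bounded extension, all the $\gamma P-P$ are therefore torsion. They have bounded degree, and so bounded order. Thus $P$ has boundedly many conjugates, contrary to $P\notin E(\bk)$.
\end{proof}

We call $x\in E^n(\bK)$ \emph{independent} if $\chi(x)\ne O$ for every non-zero character $\chi$, and we define its excess as
\[
\exc(x)=\td_{\bF(\lambda)}\bF(\lambda,x)+\rk x-n .
\]
An independent $x$ is \emph{minimal} if $\exc(x)<0$ while $\exc(\pi x)\ge0$ for every fixed surjective homomorphism $\pi:E^n\to E^{n'}$ with $n'<n$. Every independent point of negative excess has a minimal image.

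Let $x$ be minimal and let $B\ne0$ be an abelian subvariety of $E^n$ over $\bK$, with quotient map $\pi$. As $M_{\pi x}=\pi(M_x)$, the inequality $\exc(x)<\exc(\pi x)$ reads
\begin{equation}\label{min}
\td_{\bF(\lambda,\pi x)}\bF(\lambda,x)+\dim(M_x\cap\Lie B)<\dim B .
\end{equation}

\begin{proposition}\label{degree}
A minimal point has bounded degree over $\Q(\lambda)$.
\end{proposition}

\begin{proof}
The characters $\chi$ with $\chi(x)\in E(\bk)$ form a saturated subgroup. After a change of coordinates, $x=(x',x'')$, where $x''\in E^{n-l}(\bk)$ and no non-zero character sends $x'\in E^l$ into $E(\bk)$. We must show that $l=0$, so suppose $l>0$.

Let $\cY$ be the locus of $x'$ over $\bk$ and put $r=\dim(M_x\cap(\C^l\times0))$. By \eqref{min}, $\dim\cY+r\le l-1$. Choose an admissible $k$ over which $\cY$ and $x''$ are defined. For fixed $N$ and $\gamma_1,\dots,\gamma_N\in\operatorname{Gal}(\Qbar/k)$, put
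\[
y=(\gamma_1x'-x',\dots,\gamma_Nx'-x')\in E^{Nl}.
\]
Choose the $\gamma_\nu$ independently at random. Fix a non-zero character $\chi=(\chi_1,\dots,\chi_N)$, say with $\chi_1\neq0$, and fix $\delta$. Then $\chi(y)=\gamma_1\chi_1(x')-Q$, with $Q$ independent of $\gamma_1$. By Lemma \ref{lemgal}, applied with the worst $Q$ for each $i$, the probability that $\chi(y)$ has degree at most $\delta$ over $k$ tends to $0$. There are countably many pairs $(\chi,\delta)$. So a diagonal choice of the $\gamma_\nu$ makes $y$ satisfy the hypothesis of Proposition \ref{rank}.

A relation $\ell'(x')+\ell''(x'')=O$ over $\cO$ gives $\ell'(\gamma_\nu x'-x')=O$. Hence $\rk y\le Nr$. The points $x'$ and $\gamma_\nu x'$ lie on $\cY$, so $y$ has transcendence degree at most $(N+1)\dim\cY+c$, with $c$ independent of $N$. Proposition \ref{rank} gives $Nl\le N(l-1)+\dim\cY+c$, which is false for large $N$.
\end{proof}

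\section{The main estimate}

\begin{proposition}\label{mainest}
Suppose that there is an independent $x\in E^n(\bK)$ with $\exc(x)<0$. Let $p\to\infty$ be a sequence of primes with $(D/p)=-1$. Then $\log|D|\ll\log p$.
\end{proposition}

We need a zero estimate that is uniform in $p$. Let $R$ be a finitely generated torsion-free $\Z$-algebra with commuting derivations $\partial_0,\dots,\partial_n$, and let $W$ be the zero set of an ideal $I\subseteq R$. For $f\in R$ put
\[
\Phi f=\sum_\alpha\frac{\partial^\alpha f}{\alpha!}z^\alpha\in R_\Q[[z_0,\dots,z_n]] .
\]
Let $a$ be a point of $\operatorname{Spec}R$ with values in $\C$ or $\C_p$. For small $z$, the map $f\mapsto\Phi f(a,z)$ is another point, which we call $a(z)$. If $a$ is $p$-integral, this makes sense for $|z|<|p|$.

We call $a\in W$ \emph{isolated} if $z=0$ is an isolated solution of $a(z)\in W$. Equivalently, for some $l$ the ideal generated by $(z)^{l+1}$ and the $\Phi f(a,z)$, $f\in I$, has colength at most $l$. So the isolated points form a Zariski open subset of $W$ defined over $\Q$.

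\begin{lemma}\label{lemzero}
There is a constant $c$ such that, for every prime $p>c$ and every integral point $a$ with values in $\C_p$, there are at most $c$ values of $z$ with $|z|<|p|$ for which $a(z)$ is an isolated point of $W$.
\end{lemma}

\begin{proof}
The set of isolated points is a finite union of sets $W\cap\{g\ne0\}$ with $g\in R$. It is enough to treat one $g$ and to bound the number of values of one coordinate $z_\nu$. Take $m$ sets of variables $\mathbf z=(z^1,\dots,z^m)$. Let $J_m\subseteq R_\Q[[\mathbf z]]$ be generated by the $\Phi f(z^l)$ with $f\in I$, and put
\[
G_m=\prod_l\Phi g(z^l)\prod_{l<l'}(z^l_\nu-z^{l'}_\nu).
\]

We claim that $G_m\in\sqrt{J_m}$ for some $m$. The constant terms of the series $\rho$ with $\rho G_m\in\sqrt{J_m}$ form an ideal $\mathfrak a_m$ of $R_\Q$, and these ideals increase with $m$. Let $a$ be a complex point. By o-minimality of $\R_{\rm an}$ \cite{DM} there is an $m$ such that, for all $a'$ near $a$, the condition $a'(z)\in W$ has fewer than $m$ isolated solutions in a fixed small polydisc. Then $G_m$ vanishes on the analytic germ defined by $J_m$ at $(a,0)$. By the analytic Nullstellensatz and faithful flatness of completion, $\mathfrak a_m$ does not vanish at $a$. As $a$ is arbitrary, $1\in\mathfrak a_m$ for some $m$. A series with constant term $1$ is a unit, so the claim follows. Fix a power $G\in J_m$ of $G_m$.

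Choose $F_1,\dots,F_s\in J_m$ whose forms of lowest degree, $F_l^0$ of degree $e_l$, generate the initial ideal of $J_m$ in $R_\Q[\mathbf z]$. Truncating multipliers and clearing denominators, we may suppose that $F_l^0\in R[\mathbf z]$ and that $F_l$ is an $R[\mathbf z]$-combination of the generators of $J_m$. The terms of degree $e$ in $F_l$ and $G$ have denominators dividing $e!$. So, for large $p$, the series $\widetilde F_l=p^{-e_l}F_l(p\mathbf z)$ and $G(p\mathbf z)$ lie in $R_{(p)}[[\mathbf z]]$, where $R_{(p)}=R\otimes\Z_{(p)}$.

For large $p$ the Noetherian ring $R[\mathbf z]/(F^0_1,\dots,F^0_s)$ has no $p$-torsion. Thus a $p$-integral form in the initial ideal is a $p$-integral combination of the $F^0_l$. Removing initial forms one degree at a time, we get
\[
G(p\mathbf z)=\sum_lh_l\widetilde F_l,\qquad h_l\in R_{(p)}[[\mathbf z]] .
\]
At an integral point $a$, all these series converge for $|\mathbf z|<1$. So $G$ vanishes at any $m$ solutions of $a(z)\in W$ with $|z|<|p|$. Hence $z_\nu$ takes fewer than $m$ values on the solutions where $g\ne0$.
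\end{proof}

\begin{proof}[Proof of Proposition \ref{mainest}]
We may assume that $x$ is minimal. Let $\cV$ be the locus of $(\lambda,x)$ over $\bF$ in the fibered power of the Legendre family. Since $\lambda\notin\bF$ and $\exc(x)<0$,
\begin{equation}\label{dimV}
\dim\cV+\dim M_x\le n .
\end{equation}
Choose equations for $\cV$ whose coefficients are algebraic integers of bounded degree. Choose also an $n\times n$ matrix $\Theta$ over $\cO$ with kernel $M_x$ and $\Theta x=O$.

Cover the Legendre family over $\Z[1/2]$ by finitely many affine charts with \'etale coordinates $(\lambda,u)$. In each chart the elliptic logarithm $\zeta$, taken with respect to the standard invariant differential, satisfies
\begin{equation}\label{PF}
\partial_u\zeta=f_1,\qquad \lambda(1-\lambda)\partial_\lambda^2\zeta+(1-2\lambda)\partial_\lambda\zeta-\tfrac14\zeta=f_2,
\end{equation}
where $f_1,f_2$ are regular functions defined over $\Q$ \cite{Man}. The other complex solutions are obtained by adding $\C$-linear combinations of the periods.

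On a $p$-adic residue disc of the chart, the $p$-adic elliptic logarithm is $N^{-1}$ times the formal logarithm composed with multiplication by $N$, where $N$ kills the reduction. It is therefore a convergent power series on the whole disc. It satisfies \eqref{PF}: these equations are formal identities along the zero section, and their compatibility with multiplication by $N$ is an algebraic identity which holds over $\C$.

For a fibered product $U$ of $n$ charts we define a ring $R$ as follows. We invert a fixed integer in the coordinate ring of $U$, to clear the denominators of $f_1,f_2$. We then adjoin variables $\zeta_\nu,\zeta'_\nu$ for $1\le\nu\le n$, a variable $c$, and variables for the entries of $\Theta$ and the coefficients of the equations of $\cV$. Extend $\partial_\lambda,\partial_{u_1},\dots,\partial_{u_n}$ to $R$ by the following rules. They kill $c$ and the parameters. The variable $\zeta_\nu$ depends only on $(\lambda,u_\nu)$, has $\partial_\lambda\zeta_\nu=\zeta_\nu'$, and satisfies \eqref{PF} with the right sides multiplied by $c$. The derivations commute, because this system has a complex solution for all initial values. Let $W$ be defined by the equations of $\cV$ and by $\Theta\zeta=0$.

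We claim that every point of $W(\bK)$ with $c\ne0$, lying above $(\lambda,x)$ and our values of the parameters, is isolated. Identify $\bK$ with $\C$. If the claim fails, there is an irreducible germ of a curve $Z\subseteq\cV$ at $(\lambda,x)$ on which the uniformising coordinates satisfy
\[
(z_1,\dots,z_n)\in\ker\Theta+\alpha+\tau\beta
\]
for some constant vectors $\alpha,\beta$. Since $x$ is independent, $Z$ lies in no proper flat subgroup scheme. If $Z$ is not in a fiber, Proposition \ref{AS}(ii) gives $\dim\cV+\dim M_x+1\ge n+2$, against \eqref{dimV}. If $Z$ is in a fiber, let $x+B$ be the smallest coset containing it. Proposition \ref{AS}(i) gives
\[
\dim\big(\cV\cap(x+B)\big)+\dim(M_x\cap\Lie B)>\dim B .
\]
As $(\lambda,x)$ is generic in $\cV$, the first term is the transcendence degree in \eqref{min}, which is again a contradiction. This proves the claim. It is a constructible condition over $\Q$, so for almost all $i$ it holds over $\C_p$ for all conjugates of our data.

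Let $k_0\supseteq K$ be a field of bounded degree containing the coefficients of the equations of $\cV$, and embed $\Qbar$ in $\C_p$. By \eqref{siegel}, $(\lambda,x)$ has $\gg|D|^{1/3}$ conjugates over $k_0$. All of them lie on $\cV$ and are killed by $\Theta$, so their $p$-adic logarithms satisfy $\Theta\zeta=0$.

Since $p$ is inert, all conjugates of $j_E$ lie in the unramified quadratic extension of $\Q_p$. By Proposition \ref{degree}, the conjugates of $(\lambda,x)$ have bounded degree over $\Q_p$. They then lie in a single extension of bounded degree, because $\Q_p$ has boundedly many extensions of each fixed degree. They are integral points of the family, since $j_E$ is integral and $p$ is odd. Sort them according to a chart $U$ containing their reduction and to their residue modulo $p^2$. There are $p^{O(1)}$ classes.

In one class pick a conjugate. Let $a$ be the point above it at which $\zeta_\nu$ and $\zeta'_\nu$ are $c$ times the $p$-adic logarithms and their $\lambda$-derivatives. Here $c$ is a power of $p$ large enough to make $a$ integral. By Taylor's formula, the corresponding point above any other member of the class is $a(z)$, where $z$ is the difference of their coordinates and $|z|\le|p|^2$. It lies in $W$, and it is isolated by the claim. By Lemma \ref{lemzero} the class has bounded size. Hence $|D|^{1/3}\le p^{O(1)}$.
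\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{final}

Suppose that the theorem fails for some $n$ and $\Delta$. For each $i$ we then have a set $\cV_i$ and a point $(\lambda_i,x_i)\in\cV_i(\C)$ in a CM fiber, with $|D_i|>i$ and $\rk x_i\le n-\dim\cV_i$, such that the coordinates of $x_i$ satisfy no non-trivial relation over $\Z$ with coefficients at most $i$ in absolute value.

We first make these data algebraic. Fix $i$. The coefficients of the equations of $\cV_i$ lie in an extension of degree at most $\Delta$ of a rational function field $\Q(T_1,\dots,T_s)$. Take a finitely generated $\Qbar$-subalgebra of $\C$ that contains the $T_\nu$ and a primitive element of this extension, and over which $\cV_i$ and $x_i$ are defined. Its $\Qbar$-points with rational values of the $T_\nu$ are Zariski dense. Specializing at one of them preserves $\lambda_i$ and the relations over the endomorphism ring. On a dense open set it also preserves $\dim\cV_i$, creates none of the finitely many excluded relations, and sends the coefficients into a number field of degree at most $\Delta$. So we may assume that $\cV_i$ is defined over such a number field and that $x_i$ is algebraic.

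The sequence $x$ is an independent point of $E^n(\bK)$, and $(\lambda,x)$ lies on the set $\cV=(\cV_i)$, which is defined over $\bF$. Since $\lambda\notin\bF$,
\[
\exc(x)\le(\dim\cV-1)+(n-\dim\cV)-n<0 .
\]
By Proposition \ref{mainest}, $\log|D|\ll\log p$ for every sequence of inert primes $p\to\infty$.

It remains to find small inert primes. By \cite{OA2}, no Dirichlet $L$-function vanishes in $\operatorname{Re}s>7/8$. The explicit formula \cite[Chapters 19 and 20]{Dav} then gives
\[
\sum_{p\le T}\Big(\frac Dp\Big)\log p=O\big(T^{7/8}\log^2(|D|T)\big).
\]
For $T=(\log|D|)^{20}$, the sum over $T/2<p\le T$ is therefore $o(T)$. The sum of $\log p$ over the same range is asymptotic to $T/2$, and the primes dividing $D$ contribute at most $\log|D|$ to it. So some prime in $(T/2,T]$ has $(D/p)=-1$. For these primes $p\to\infty$ and $\log p=o(\log|D|)$. This contradiction proves Theorem \ref{mainthm}.

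\end{document}
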